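\documentclass[11pt]{article}
\usepackage{indentfirst}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage{braket}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{example}{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ED}{E_{\mathrm D}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\df}{def}

\title{The Capacity of Conference Key Agreement\\ over Pure States Is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At what rate can a pure state of $K$ users be turned into a common secret key, or into GHZ states, by local operations and classical communication (LOCC)? For two users the answer is the entropy of entanglement, and for networks of GHZ states it is a minimum over partitions. We show that for general pure states no algorithm finds the rate to within one bit, already for eight users. From a Turing machine we construct a state whose capacity equals a given integer if the machine halts, and is smaller by a computable amount if it does not. The capacity therefore has no computable characterization, and no computable sequence of upper bounds converges to it for all states.
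\end{abstract}

\allowdisplaybreaks
\emergencystretch=3em

\section{Introduction}\label{sec:intro}

Two users who share many copies of a pure state can convert them into Bell pairs, and the best rate is the entropy of either share \cite{BBPS96}. With $K$ users, the natural targets are a key known to all of them, a \emph{conference key}, and GHZ states held by all of them. The best rates per copy under LOCC are the \emph{conference key capacity} $C$ and the \emph{GHZ distillation capacity} $\ED$. For pure states the two are equal \cite{Sun26}. Finding their value is a basic problem of the asymptotic theory of multipartite entanglement that began with \cite{Bennett00}.

There are good reasons to expect a formula. A pure state leaves the eavesdropper with no side information, and for classical sources without such side information Csisz\'ar and Narayan expressed the key capacity as a linear program \cite{CN04}. For general pure states there are lower bounds on $\ED$ \cite{SVW05,VC19,SW22}, several of them built on that program. Recently Sun found a matching converse for all networks of independent GHZ states \cite{Sun26}. Ishihara, Roga and Takeoka \cite{IRT26} and Shekhar and Elkouss \cite{SE26} gave upper bounds that apply to every state and are tight on networks of bipartite pure states. The question that remains is whether the lower and upper bounds can be made to meet, in a form that can be evaluated, on all pure states. We show that they cannot.

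\subsection{Main result}\label{sec:intro-result}

From any Turing machine we construct a pure state $\psi$ of eight users, an integer $\ell$ and a rational number $\gamma>0$ such that
\begin{align*}
C(\psi)=\ED(\psi)\ \begin{cases}\ =\ell&\text{if the machine halts,}\\ \ \le\ell-\gamma&\text{if it does not}\end{cases}
\end{align*}
(Theorem~\ref{thm:main}). Since $\gamma$ is known, tensor powers of $\psi$ make the gap as large as we like. So no algorithm estimates the capacity to within any fixed number of bits, however long it runs (Corollary~\ref{cor:approx}). This excludes every formula that optimizes entropies over auxiliary systems of computable size, and every convergent hierarchy of computable upper bounds. It also answers, for multipartite pure states, the question of whether asymptotic LOCC conversion rates are computable.

Decidability questions for asymptotic quantum rates were raised in \cite{WCP11}. For channels, the quantum capacity is QMA-hard and a restricted entanglement-assisted zero-error capacity is uncomputable \cite{BMZ26}. For bipartite mixed states, the computability of distillable entanglement is noted as open in \cite{Lami26}. The closest classical results are the undecidability of network coding and of the recognition of entropic and almost entropic polymatroids \cite{Li23,KY22,Yashfe25}. They concern exact feasibility with a growing number of variables, and they leave approximation possible. Here the number of users is fixed, the schemes may have vanishing error, and approximation itself is impossible.

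The proof rests on two external results. One is the undecidability theorem for finite permutation actions by which Bowen, Chapman, Lubotzky and Vidick refuted the Aldous--Lyons conjecture \cite{BCLV24,BCV25}, which strengthens $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY20}. The other is the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT25}.

\subsection{The idea of the converse}\label{sec:intro-idea}

In our state, user $6$ holds a string $x$, users $1,\dots,5$ hold functions $y_1(x),\dots,y_5(x)$ of it, their \emph{views}, and users $7$ and $8$ both hold a string $t$. The only link between $x$ and $t$ is a sign $(-1)^{t\cdot s(x)}$, where $s(x)$ is a substring of $x$. To share a key with users $1,\dots,5$, user $6$ would measure $x$. To share one with users $7$ and $8$, it would instead measure $s(x)$ in the Hadamard basis. It can do both if it finds a variable $M$ that is independent of $s(x)$ and yet says much about every view.

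The first step shows that every good scheme, whatever quantum operations it uses, yields such a classical variable (Lemma~\ref{lem:entropy}). As in \cite{Sun26}, we compare the actual run of the scheme with runs of the same scheme on other inputs. Here one of them is the input measured in the computational basis. Interference can make an outcome exponentially more likely in the actual run than in this classical run. We bound the gain by a conditional entropy, and the views are chosen so that users $1$ and $2$ pay for it in full.

The remaining steps find the structure of the set of strings $x$ left by one value of $M$. The views of users $1,2,3$ force this set to be nearly linear, and so to be described by a matrix (Lemma~\ref{lem:linear}). The view of user $4$ forces the matrix to repeat one block along its diagonal. One part of the view of user $5$ forces it to be nearly a permutation matrix (Lemma~\ref{lem:erasure}), and the other part tests equations on the permutation. A good scheme on $N$ copies thus gives permutations of a finite set that nearly satisfy prescribed local conditions. Whether such permutations exist is undecidable, with a gap.

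\section{Problem Statement and Main Result}\label{sec:model}

We use the model of \cite{Sun26}. Logarithms are to base $2$, $\F=\F_2$, and $(a)_+=\max\{a,0\}$.

\emph{Resources.} The users $1,\dots,K$ share $N$ copies of a finite-dimensional pure state $\ket\psi$. A state is given to an algorithm by its list of amplitudes, which are rational in this paper.

\emph{Operations.} The users apply local operations and broadcast classical messages, adaptively, for any finite number of rounds. The list of all messages is the \emph{public communication} $F$. At the end, user $k$ measures a key $W_k\in\{0,1\}^L$. On an input $\varrho$, the event $F=f$, $W_1=w_1,\dots,W_K=w_K$ has probability
\begin{align}
\Tr\Big[\varrho\bigotimes_{k=1}^K\Gamma_{k,f,w_k}\Big], \label{eq:effects}
\end{align}
where $\Gamma_{k,f,w}$ is a positive operator on the share of user $k$, and the tensor products in \eqref{eq:effects} sum to the identity \cite[Section~2]{Sun26}. We write $\Gamma_{k,f}=\sum_w\Gamma_{k,f,w}$. Section~\ref{sec:converse} needs no other property of LOCC.

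\emph{Requirements.} A scheme has \emph{error} $\varepsilon$ if
\begin{align}
\Pr\{W_1=\dots=W_K\}\ge1-\varepsilon,\qquad \tfrac12\|P_{FW_1}-P_F\otimes U_L\|_1\le\varepsilon, \label{eq:require}
\end{align}
with $U_L$ uniform on $\{0,1\}^L$.

\begin{definition}\label{def:cap}
The capacity $C(\psi)$ is the supremum of the $R$ such that schemes with $L\ge RN$ have error tending to $0$ as $N\to\infty$. The capacity $\ED(\psi)$ is the corresponding supremum for producing $L$ GHZ states of all users with vanishing error in trace distance.
\end{definition}

By \cite[Lemma~3]{Sun26}, $C(\psi)=\ED(\psi)$ for every pure state, so we work with $C$.

\begin{theorem}[Halting and capacity]\label{thm:main}
For every $K\ge8$ there is an algorithm that maps each Turing machine to a pure $K$-user state $\psi$ with rational amplitudes, an integer $\ell$ and a rational $\gamma>0$, with the following property. If the machine halts, then $C(\psi)=\ED(\psi)=\ell$. If it does not halt, then $C(\psi)=\ED(\psi)\le\ell-\gamma$.
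\end{theorem}

\begin{corollary}[No computable characterization]\label{cor:approx}
Fix $K\ge8$ and $c>0$. No algorithm, given a pure $K$-user state $\psi$, outputs a number within $c$ of $C(\psi)$. No algorithm, given $\psi$, lists a sequence of rational numbers with infimum $C(\psi)$. The same holds for $\ED$.
\end{corollary}

\begin{proof}
By Definition~\ref{def:cap}, $C(\psi^{\otimes T})=T\,C(\psi)$. For $T>2c/\gamma$, an estimate of this number to within $c$ tells whether the machine halts. A list with infimum $C(\psi)$ contains a number below $\ell$ exactly when the machine does not halt, so producing the list while running the machine also decides halting.
\end{proof}

\section{The States}\label{sec:states}

We first state the halting problem as a question about ranks, and then build the state. Ranks are over $\F$. A map defined on one letter is applied to strings of $N$ letters one letter at a time. For $n=mr$ we cut a letter $u\in\F^n$ into $m$ \emph{slots} $u^1,\dots,u^m\in\F^r$. A string $u\in\F^{nN}$ then has slots $u^l\in\F^{rN}$, and an $nN\times nN$ matrix $\Phi$ has $m\times m$ blocks $\Phi_{l,l'}$ of size $rN$. The matrix $I_m\otimes\Pi$ applies $\Pi$ to every slot.

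\begin{lemma}[A rank test]\label{lem:test}
There is an algorithm that maps each Turing machine to integers $m\ge2$ and $r$, with $4\mid r$ and $n=mr$, a rational $\beta>0$, and linear maps $\Delta,\Theta$ on $\F^n\times\F^n$, with the following properties.
\begin{itemize}
\item[(a)] $\Delta=(\Delta^2,\dots,\Delta^m)$, where $\Delta^l(u,v)\in\F^r$ is $u^l$ plus a linear function of $u^1$ and $v^1,\dots,v^{l-1}$.
\item[(b)] For an $nN\times nN$ matrix $\Phi$, let $\tau(\Phi)$ be the rank of the map $u\mapsto(\Delta(u,\Phi u),\Theta(u,\Phi u))$ on $\F^{nN}$. For an $rN\times rN$ permutation matrix $\Pi$, define its \emph{defect} by
\begin{align*}
\df(\Pi)=\tau(I_m\otimes\Pi)/N-(n-r).
\end{align*}
The infimum of $\df(\Pi)$ over all $N$ and $\Pi$ is $0$ if the machine halts, and is at least $\beta$ otherwise.
\end{itemize}
\end{lemma}

The proof, a translation of \cite{BCLV24,BCV25}, is in Appendix~\ref{app:test}. Fix a machine and the output of Lemma~\ref{lem:test}, and let $\ell=4n$.

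\emph{The string $x$.} One letter is
\begin{align*}
x=(a,a',e,e')\in\F^{12n},\qquad a=(u,v,b),\qquad a'=(u',v',b'),
\end{align*}
with $u,v,u',v',e,e'\in\F^n$ and $b,b'\in\F^{3n}$. The substring that enters the sign is
\begin{align*}
s(x)=(u,v',e,e')\in\F^\ell .
\end{align*}
We call $(e,e')$ the \emph{pattern}. The bits $b,b'$ serve only to balance the rates of the users.

\emph{The views.} Let $J(u^1,\dots,u^m)=(0,u^1,\dots,u^{m-1})$ be the shift of slots. Set
\begin{gather*}
y_1=a,\qquad y_2=a',\qquad y_3=a+a',\qquad y_4=(u+Ju',\,v+Jv',\,b),\\
y_5=\big(\Delta(u,v),\ \Theta(u,v),\ b_1,\dots,b_\nu,\ e,\ e',\ g\big),\qquad y_6=x.
\end{gather*}
Here $g\in\F^{2n}$ is selected by the pattern: $g_i$ is the $i$th bit of $(u',v')$ if the $i$th bit of $(e,e')$ is $1$, and $g_i=b_i'$ otherwise. The number $\nu$ is $15n/4-r-h$, where $h$ is the rank of $(\Delta,\Theta)$ on one letter. Since $n-r\le h\le2n$, we have $0\le\nu\le3n$. For uniform $x$ and $j\le5$, the view $y_j$ is uniform on a set of $2^{c_j+\ell}$ values, where
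\begin{align}
c_1=c_2=c_3=c_4=n,\qquad c_5=(n-r)+2n+\tfrac34n. \label{eq:budgets}
\end{align}
Thus $c_j$ is the number of bits that user $j$ holds beyond a key of rate $\ell$.

\emph{The state.} For $K=8$,
\begin{align}
\ket\psi=2^{-8n}\sum_{x\in\F^{12n}}\ \sum_{t\in\F^\ell}(-1)^{t\cdot s(x)}\ \Big(\bigotimes_{k=1}^6\ket{y_k(x)}_k\Big)\ket t_7\ket t_8 . \label{eq:state}
\end{align}
For $K>8$, each further user receives a copy of $\ket t$.

\section{Proof of Theorem~\ref{thm:main}: Converse}\label{sec:converse}

We show that a scheme of rate close to $\ell$ gives a permutation of small defect. It suffices to treat $K=8$, since grouping users $8,\dots,K$ into one cannot lower the capacity and gives \eqref{eq:state} up to a local isometry. Section~\ref{sec:entropy} removes the quantum operations, Section~\ref{sec:code} passes from entropies to a set of strings, and Sections~\ref{sec:linear}--\ref{sec:finish} determine the structure of this set. For a random string $X$ we write $S=s(X)$ and $Y_j=y_j(X)$.

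\subsection{An entropy inequality for all schemes}\label{sec:entropy}

The next proof combines the comparison of runs in \cite{Sun26} with a change of measure, in the manner of \cite{TW20}.

\begin{lemma}[From a scheme to a distribution]\label{lem:entropy}
Suppose a scheme on $N$ copies of \eqref{eq:state} has $L\ge(\ell-\gamma)N$ and error $\varepsilon\le1/16$. Then there are finite random variables $X\in\F^{12nN}$ and $M$ such that
\begin{align}
H(S\,|\,M)&\ge(\ell-2\gamma)N-13, \label{eq:flat}\\
\sum_{j=1}^5\big(H(Y_j\,|\,M)-c_jN\big)_+&\le H(X\,|\,S,M)+9\gamma N+33. \label{eq:budget}
\end{align}
\end{lemma}

\begin{proof}
Write
\begin{align*}
\ket\psi^{\otimes N}=2^{-\ell N/2}\sum_{s,t}(-1)^{t\cdot s}\ket{\xi_s}\ket t\ket t,\qquad \ket{\xi_s}=2^{-6nN}\sum_{x:\,s(x)=s}\ \bigotimes_{k=1}^6\ket{y_k(x)}.
\end{align*}
We use three runs of the scheme. In the \emph{actual run}, $P(f,w)$ is the probability that $F=f$ and all eight keys equal $w$. In the other two, users $7$ and $8$ receive independent maximally mixed states, which contribute the factor
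\begin{align*}
\kappa_f=2^{-2\ell N}\,\Tr\Gamma_{7,f}\,\Tr\Gamma_{8,f}.
\end{align*}
In the \emph{cut run}, users $1,\dots,6$ receive their true marginal $\sum_s\ket{\xi_s}\!\bra{\xi_s}$. The probability that $F=f$ and their six keys equal $w$ is
\begin{align*}
Q'(f,w)=\kappa_f\sum_s\alpha_s^2,\qquad \alpha_s=\Big\|\Big(\bigotimes_{k=1}^6\Gamma_{k,f,w}^{1/2}\Big)\ket{\xi_s}\Big\|,
\end{align*}
where the notation suppresses the dependence of $\alpha_s$ on $(f,w)$. In the \emph{classical run}, they receive the basis states $\ket{y_k(x)}$ for a uniform $x$. The probability of $x$ together with the same event is
\begin{align}
Q(x,f,w)=2^{-12nN}\kappa_f\prod_{k=1}^6\bra{y_k(x)}\Gamma_{k,f,w}\ket{y_k(x)}. \label{eq:Q}
\end{align}

\emph{Step 1: good outcomes.} Call $(f,w)$ \emph{good} if $P(f,w)>0$ and
\begin{itemize}
\item[(i)] $P_{FW_1}(f,w)\le2\cdot2^{-L}P_F(f)$,
\item[(ii)] $\Tr\Gamma_{k,f,w}\le12\cdot2^{-L}\Tr\Gamma_{k,f}$ for $k=7,8$,
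\item[(iii)] $Q'(f,w)\le12\,P(f,w)$.
\end{itemize}
By \eqref{eq:require}, $P$ has total mass at least $1-\varepsilon$, and $P\le P_{FW_1}$. Under $P_{FW_1}$, condition (i) fails with probability at most $2\varepsilon$. Under $P_F\otimes U_L$, condition (ii) fails with probability at most $1/6$ by Markov's inequality, and so under $P_{FW_1}$ with probability at most $1/6+\varepsilon$. Since $Q'$ has total mass at most $1$, condition (iii) fails on a set of $P$-mass at most $1/12$. The good outcomes therefore have $P$-mass at least $3/4-4\varepsilon\ge1/2$.

\emph{Step 2: a good outcome is spread over $s$.} Fix a good $(f,w)$. Let $\mu=2^{-\ell N}\sum_s\alpha_s$ and $\Lambda=144\cdot2^{2\gamma N}$. Then
\begin{align}
\sqrt{P(f,w)}\ &\overset{(a)}{\le}\ 2^{-\ell N/2}\sum_s\alpha_s\sum_t\sqrt{\bra t\Gamma_{7,f,w}\ket t\,\bra t\Gamma_{8,f,w}\ket t}\notag\\
&\overset{(b)}{\le}\ 2^{\ell N/2}\mu\sqrt{\Tr\Gamma_{7,f,w}\,\Tr\Gamma_{8,f,w}}\ \overset{(c)}{\le}\ \mu\sqrt{\Lambda\,2^{\ell N}\kappa_f}, \label{eq:amp}
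\end{align}
by (a) the triangle inequality, (b) Cauchy--Schwarz, and (c) condition (ii) with $L\ge(\ell-\gamma)N$. With (iii), this gives $2^{-\ell N}\sum_s\alpha_s^2\le12\Lambda\mu^2$. By the Paley--Zygmund inequality, the set $\cS_{f,w}=\{s:\alpha_s\ge\mu/2\}$ has size
\begin{align}
|\cS_{f,w}|\ge2^{\ell N}/(48\Lambda). \label{eq:spread}
\end{align}
Let $Z_s=\sum_{x:\,s(x)=s}\sqrt{Q(x,f,w)}$. The triangle inequality gives $\sqrt{\kappa_f}\,\alpha_s\le Z_s$, so \eqref{eq:amp} implies
\begin{align}
P(f,w)\le4\Lambda\,2^{\ell N}Z_s^2\qquad\text{for all }s\in\cS_{f,w}. \label{eq:Z}
\end{align}

\emph{Step 3: a new distribution.} Define a distribution $R$ of $(F,W,X)$ as follows. Draw $(f,w)$ from $P$ conditioned on being good, draw $s$ uniformly from $\cS_{f,w}$, and draw $x$ with $s(x)=s$ with probability
\begin{align*}
R(x|f,w,s)=\sqrt{Q(x,f,w)}\,/\,Z_s .
\end{align*}
Let $M=(F,W)$. From now on, entropies and expectations are under $R$. Inequality \eqref{eq:flat} follows from \eqref{eq:spread}. Step~1, \eqref{eq:spread} and \eqref{eq:Z} give $R(f,w,s)\le384\Lambda^2Z_s^2$. Substituting $Q=R(x|f,w,s)^2Z_s^2$, we obtain
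\begin{align}
\E\log\frac{R(X,F,W)}{Q(X,F,W)}\ \le\ \E\log\frac{384\Lambda^2}{R(X|F,W,S)}\ \le\ H(X\,|\,S,M)+4\gamma N+23. \label{eq:upper}
\end{align}

\emph{Step 4: the users decode separately.} By \eqref{eq:Q},
\begin{align*}
Q(x,f,w)=Q_{XF}(x,f)\prod_{k=1}^6Q_k\big(w\,|\,f,y_k(x)\big),
\end{align*}
where $Q_{XF}$ is the distribution of $(X,F)$ in the classical run, and $Q_k(w|f,y)=\bra y\Gamma_{k,f,w}\ket y/\bra y\Gamma_{k,f}\ket y$ is a distribution on $w$. Since $y_6=x$, the left side of \eqref{eq:upper} equals
\begin{align}
D\big(R\,\|\,Q_{XF}Q_6\big)+\sum_{j=1}^5\E\log\frac1{Q_j(W|F,Y_j)}\ \ge\ \sum_{j=1}^5H(W\,|\,F,Y_j). \label{eq:lower}
\end{align}
By (i), $R(f,w)\le4\cdot2^{-L}P_F(f)$, so $H(W\,|\,F)\ge L-2+D(R_F\|P_F)\ge L-2$. As $Y_j$ takes at most $2^{(c_j+\ell)N}$ values,
\begin{align*}
H(W\,|\,F,Y_j)=H(W\,|\,F)+H(Y_j\,|\,M)-H(Y_j\,|\,F)\ge H(Y_j\,|\,M)-c_jN-\gamma N-2.
\end{align*}
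The left side is nonnegative, so $(H(Y_j\,|\,M)-c_jN)_+\le H(W\,|\,F,Y_j)+\gamma N+2$. Summing over $j$ and using \eqref{eq:upper} and \eqref{eq:lower} gives \eqref{eq:budget}.
\end{proof}

\subsection{From the inequality to a code}\label{sec:code}

The term $H(X\,|\,S,M)$ in \eqref{eq:budget} is the gain from interference. We now cancel it and state what remains in terms of a set.

\begin{definition}\label{def:code}
For $1/N\le\delta\le1$, a \emph{$\delta$-code} of length $N$ is a set $\cX\subseteq\F^{12nN}$ on which $s$ is injective, with
\begin{align*}
|\cX|\ge2^{(\ell-\delta)N},\qquad |y_j(\cX)|\le2^{(c_j+\delta)N}\quad(j=1,\dots,5).
\end{align*}
\end{definition}

\begin{lemma}[Good schemes give codes]\label{lem:code}
If $0<\gamma\le1/27$ and $C(\psi)>\ell-\gamma$, then there is a $27\gamma$-code.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:entropy} to a scheme with $\gamma N\ge33$, and write $\bar H(\cdot)=H(\cdot\,|\,M)/N$ and $\bar I(\cdot\,;\cdot)=I(\cdot\,;\cdot\,|\,M)/N$. Then $\bar H(S)\ge4n-3\gamma$. Since $X$ consists of $Y_1$, $Y_2$ and the pattern,
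\begin{align*}
\bar H(X\,|\,S)=\bar H(X)-\bar H(S)\le\bar H(Y_1,Y_2)-2n+3\gamma.
\end{align*}
Insert this in \eqref{eq:budget} and bound the terms $j=1,2$ from below by $\bar H(Y_j)-n$. The result is
\begin{align*}
\bar I(Y_1;Y_2)+\sum_{j=3}^5\big(\bar H(Y_j)-c_j\big)_+\le13\gamma.
\end{align*}
Since $Y_3=Y_1+Y_2$, we also get $\bar H(Y_1)\le\bar H(Y_1\,|\,Y_2)+13\gamma\le\bar H(Y_3)+13\gamma$, and the same for $Y_2$. Hence $\bar H(Y_j)\le c_j+26\gamma$ for all $j\le5$.

Now take $T$ independent copies of $(X,M)$, and let $N'=NT$. By the law of large numbers, with probability tending to $1$,
\begin{align*}
R(S^T|M^T)\le2^{-(\ell-4\gamma)N'},\qquad R(Y_j^T|M^T)\ge2^{-(c_j+27\gamma)N'}\quad(j\le5).
\end{align*}
For large $T$, fix a value of $M^T$ given which these inequalities hold with probability at least $1/2$. The strings that satisfy them have at least $\frac122^{(\ell-4\gamma)N'}$ values of $s$ and at most $2^{(c_j+27\gamma)N'}$ values of $y_j$. Keeping one string for each value of $s$ gives a $27\gamma$-code of length $N'$.
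\end{proof}

In the rest of this section, $\cX$ is a $\delta$-code of length $N$, and $q=2^{nN}$. The constants in $O(\cdot)$ are computable from $n$ and do not depend on $N$ or $\delta$. We write $A\lesssim B$ for $A\le2^{O(\delta)N}B$.

\subsection{Codes are nearly linear}\label{sec:linear}

Three variables $a$, $a'$, $a+a'$ are the usual way to impose a group structure by entropy conditions, as in \cite{Li23,KY22}. With an error of $\delta N$ bits we need the following quantitative form.

\begin{fact}\label{fact:pfr}
There is an absolute constant $c_0$ with the following property. Let $B\ge2$, let $\cA_1,\cA_2,\cA_3$ be subsets of a finite vector space over $\F$, each of size at most $Bq$, and suppose that $a+a'\in\cA_3$ for at least $q^2/B$ pairs $(a,a')\in\cA_1\times\cA_2$. Then some coset of a subspace of size at most $Bq$ contains at least $B^{-c_0}q$ elements of $\cA_1$.
\end{fact}

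Indeed, $|\cA_1|,|\cA_2|\ge q/B^2$. The Balog--Szemer\'edi--Gowers theorem \cite[Theorem~2.29]{TV06} and the Ruzsa triangle inequality give $\cA\subseteq\cA_1$ with $|\cA|\ge B^{-O(1)}q$ and $|\cA+\cA|\le B^{O(1)}|\cA|$. By \cite{GGMT25}, a set with $|\cA+\cA|\le B'|\cA|$ is covered by at most $2(B')^{12}$ cosets of a subspace of size at most $|\cA|$, and one of these cosets is as required.

\begin{lemma}[Linear structure]\label{lem:linear}
There are an invertible $nN\times nN$ matrix $\Phi$ and a subset $\cX_0\subseteq\cX$ with $|\cX_0|\gtrsim q^4$, on which $v+\Phi u$ and $v'+\Phi u'$ are both constant.
\end{lemma}

\begin{proof}
\emph{Step 1: one coset for $a$.} Delete the strings whose value of $a$ occurs in fewer than $|\cX|/(2|y_1(\cX)|)$ strings. At least half of $\cX$ remains, and each remaining value of $a$ occurs $\gtrsim q^3$ times. There are only $q^2$ patterns, so the remaining strings contain $\gtrsim q^2$ different pairs $(a,a')$. Each of $a$, $a'$ and $a+a'$ takes $\lesssim q$ values. By Fact~\ref{fact:pfr}, there is a subspace $\cC$ with $|\cC|\lesssim q$, one of whose cosets contains $\gtrsim q$ of the remaining values of $a$. Keep the $\gtrsim q^4$ strings with $a$ in this coset.

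\emph{Step 2: one coset for $a'$.} Let $X$ be uniform on the kept strings, and let $\sigma$ be the quotient map modulo $\cC$. Since $\sigma(Y_1)$ is constant, $\sigma(Y_2)$ is a function of $Y_3$. Therefore
\begin{align*}
H(\sigma(Y_2))=H(Y_3)-H(Y_3\,|\,\sigma(Y_2))\le H(Y_3)-H(Y_1\,|\,Y_2)=O(\delta)N,
\end{align*}
because $H(Y_1\,|\,Y_2)\ge H(X)-2nN-H(Y_2)\ge(n-O(\delta))N$. The most likely value of $\sigma(Y_2)$ thus has probability $\gtrsim1$. Keep the $\gtrsim q^4$ strings with this value.

\emph{Step 3: the matrix.} Since $s=(u,v',e,e')$ is injective, each of $u$ and $v'$ takes $\gtrsim q$ values on the kept strings. So the projections $(u,v,b)\mapsto u$ and $(u,v,b)\mapsto v$ both have rank at least $(n-O(\delta))N$ on $\cC$, and their kernels in $\cC$ have dimension $O(\delta)N$. Let $\cC_0$ be a complement in $\cC$ of the sum of the two kernels. Both projections are injective on $\cC_0$, so some invertible $\Phi$ satisfies $v=\Phi u$ on $\cC_0$. Then $v+\Phi u$ takes $\lesssim1$ values on each coset of $\cC$. Let $\cX_0$ consist of the kept strings with the most frequent value of $(v+\Phi u,\,v'+\Phi u')$.
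\end{proof}

\subsection{A test for permutation matrices}\label{sec:erasure}

The pattern shows user $5$ a random part of $(u',\Phi u')$. The rank of this part is smallest when $\Phi$ is a permutation matrix, and we need a stable form of this statement. For a $d\times d$ matrix $\Phi$, let $\rho(A,B)$ be the rank of its submatrix $\Phi[A,B]$ with rows $A$ and columns $B$. Let
\begin{align*}
G(p,p')=\E\,\rho(A,B),
\end{align*}
where $A$ contains each row with probability $p$ and $B$ contains each column with probability $p'$, all independently.

\begin{example}
For a permutation matrix, $\rho(A,B)$ counts the ones in the submatrix, so $G(p,p')=pp'd$. For $d=2$ this gives $G(\frac12,\frac12)=8/16$. The invertible matrix $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ gives $9/16$.
\end{example}

The proof below eliminates a small random set of rows and columns, a device related to the pinning lemma of \cite{Montanari08}.

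\begin{lemma}[Random submatrices]\label{lem:erasure}
If $\Phi$ is invertible, then $G(\frac12,\frac12)\ge d/4$. If moreover $G(\frac12,\frac12)\le(\frac14+\theta)d$ with $0<\theta\le1$, then some permutation matrix $\Phi'$ satisfies $\rk(\Phi+\Phi')\le70\,\theta^{1/3}d$.
\end{lemma}

\begin{proof}
\emph{Step 1: the shape of $G$.} We have $\partial_pG=\sum_i\E[\rho(A\cup i,B)-\rho(A\setminus i,B)]$. The increment in the brackets indicates that row $i$, restricted to $B$, is independent of the other rows of $A$. It is nonincreasing in $A$ and nondecreasing in $B$. So $G$ is concave in $p$, and likewise in $p'$. Also, $\partial_p\partial_{p'}G$ is the sum over $(i,j)$ of the expected second differences of $\rho$ in row $i$ and column $j$, and these differences are nonnegative.

By invertibility, $G(p,p')-pp'd$ vanishes on the boundary of $[0,1]^2$. By concavity it is nonnegative, which proves the first claim. A nonnegative concave function on $[0,1]$ is at most twice its value at $\frac12$. Using this in each variable,
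\begin{align}
G(p,p')\le(pp'+4\theta)d\qquad\text{for all }p,p'\in[0,1]. \label{eq:G}
\end{align}

\emph{Step 2: a Schur complement.} Fix $A,B$. Let $A^*$ be the set of rows $i\notin A$ with $\rho(A\cup i,B)=\rho(A,B)$, and define $B^*$ in the same way for columns. Let $\Xi=\Phi[A,B]$, choose $\Xi^-$ with $\Xi\,\Xi^-\Xi=\Xi$, and put
\begin{align*}
\Psi=\Phi+\Phi[\,\cdot\,,B]\ \Xi^-\,\Phi[A,\,\cdot\,].
\end{align*}
For $i\in A^*$ and $j\in B^*$, row and column elimination gives $\rho(A\cup i,B\cup j)=\rho(A,B)+\Psi_{ij}$, with $\Psi_{ij}$ read as the integer $0$ or $1$. So the second difference at $(i,j)$ is $\Psi_{ij}$. Let $\Psi^*$ be $\Psi$ with all entries outside $A^*\times B^*$ set to zero. Let $z$ be the number of its ones, and let $o=2d-|A^*|-|B^*|$. By Step~1,
\begin{align}
\E z\le\partial_p\partial_{p'}G,\qquad \E o\le(p+p')d+\partial_pG+\partial_{p'}G. \label{eq:zo}
\end{align}
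We have $\rk(\Phi+\Psi^*)\le|A|+o\le2o$. Hence $\Psi^*$ has rank at least $d-2o$, and so it has at least $d-2o$ ones in distinct rows and columns. Extend these to a permutation matrix $\Phi'$. The matrices $\Psi^*$ and $\Phi'$ differ in at most $z+d-2(d-2o)$ entries, so
\begin{align}
\rk(\Phi+\Phi')\le z-d+6o. \label{eq:dist}
\end{align}

\emph{Step 3: averaging.} Let $\eta=\theta^{1/3}$ and draw $(p,p')$ uniformly from $[0,\eta]^2$. Integrating \eqref{eq:zo}, and using \eqref{eq:G} and $G(0,\cdot)=G(\cdot,0)=0$, gives
\begin{align*}
\E z\le d+4\theta d/\eta^2,\qquad \E o\le3\eta d+8\theta d/\eta.
\end{align*}
The right side of \eqref{eq:dist} therefore has mean at most $(22\eta+48\eta^2)d\le70\eta d$, and some choice of $A,B$ does at least as well.
\end{proof}

\subsection{From a code to a permutation}\label{sec:finish}

\begin{lemma}[Codes pass the rank test]\label{lem:perm}
If there is a $\delta$-code, then there is a permutation matrix $\Pi$ with $\df(\Pi)=O(\delta^{1/6})$.
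\end{lemma}

\begin{proof}
Take $\Phi$ and $\cX_0$ from Lemma~\ref{lem:linear}. A string in $\cX_0$ is determined by $(u,u',e,e')$, so each pattern occurs in at most $q^2$ strings. Call a pattern \emph{heavy} if it occurs in at least $|\cX_0|/(2q^2)$ strings. The heavy patterns cover at least half of $\cX_0$, so there are $\gtrsim q^2$ of them, and each comes with $\gtrsim q^2$ of the $q^2$ pairs $(u,u')$. Counting fibers shows that an affine map of $(u,u')$ of rank $\rho$ takes $\gtrsim2^\rho$ values on the strings with a given heavy pattern.

\emph{Step 1: user $4$.} On $\cX_0$, the view $y_4$ determines $(u+Ju',\,\Phi u+J\Phi u')$, a map of rank $nN+\rk(\Phi J+J\Phi)$. Since $y_4$ takes $\lesssim q$ values,
\begin{align*}
\rk(\Phi J+J\Phi)=O(\delta)N.
\end{align*}
For $l'<m$, block $(l,l')$ of $\Phi J+J\Phi$ is $\Phi_{l,l'+1}+\Phi_{l-1,l'}$, with $\Phi_{0,l'}=0$. By induction on $l$,
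\begin{align}
\rk\Phi_{l,l'}=O(\delta)N\quad(l<l'),\qquad \rk(\Phi_{l,l}+\Phi_{1,1})=O(\delta)N. \label{eq:blocks}
\end{align}
Changing $\Phi$ by a matrix of rank $\rho$ changes $\tau(\Phi)$ by at most $\rho$. If the blocks above the diagonal are set to zero, then $u\mapsto\Delta(u,\Phi u)$ becomes surjective, by Lemma~\ref{lem:test}(a). Hence
\begin{align}
\tau(\Phi)\ge(n-r-O(\delta))N. \label{eq:taulow}
\end{align}

\emph{Step 2: user $5$.} Let $\varphi(e,e')$ be the rank of the coordinates of $(u',\Phi u')$ selected by the pattern, as linear forms in $u'$. Identifying $e,e'$ with their supports,
\begin{align*}
\varphi(e,e')=|e|+\rk\Phi[e',e^{\mathrm c}],
\end{align*}
so its mean over all patterns is $nN/2+G(\frac12,\frac12)$. Flipping one of the $2nN$ bits of the pattern changes $\varphi$ by at most $1$. By McDiarmid's inequality, $\varphi$ is more than $\zeta N$ below its mean on at most a fraction $\exp(-\zeta^2N/n)$ of the patterns. For a suitable $\zeta=O(\sqrt\delta)$, this excludes at most half of the heavy patterns.

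For each heavy pattern, $y_5$ determines an affine map of $u$ of rank $\tau(\Phi)$ and an affine map of $u'$ of rank $\varphi(e,e')$. It also contains the pattern. So
\begin{align*}
\log|y_5(\cX)|\ge2nN+\tau(\Phi)+nN/2+G(\tfrac12,\tfrac12)-O(\sqrt\delta)N.
\end{align*}
Comparing with \eqref{eq:budgets} and Definition~\ref{def:code},
\begin{align*}
\big[\tau(\Phi)-(n-r)N\big]+\big[G(\tfrac12,\tfrac12)-nN/4\big]\le O(\sqrt\delta)N.
\end{align*}
The first bracket is at least $-O(\delta)N$ by \eqref{eq:taulow}, and the second is nonnegative by Lemma~\ref{lem:erasure}. Each is therefore at most $O(\sqrt\delta)N$.

\emph{Step 3: the permutation.} Lemma~\ref{lem:erasure} now gives a permutation matrix $\Phi'$ with $\rk(\Phi+\Phi')=O(\delta^{1/6})N$. It satisfies \eqref{eq:blocks} with $\delta^{1/6}$ in place of $\delta$. The rank of a block of $\Phi'$ is the number of its ones, so the blocks above the diagonal contain $O(\delta^{1/6})N$ ones. A permutation moves as many points into the first $l$ slots as out of them, for every $l$, so the same holds below the diagonal. Completing $\Phi'_{1,1}$ to a permutation matrix $\Pi$ thus adds $O(\delta^{1/6})N$ ones, and
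\begin{align*}
\rk(\Phi+I_m\otimes\Pi)=O(\delta^{1/6})N.
\end{align*}
With the bound on $\tau(\Phi)$ from Step~2, this gives $\df(\Pi)=O(\delta^{1/6})$.
\end{proof}

\begin{proof}[Proof of the converse in Theorem~\ref{thm:main}]
Write the bound of Lemma~\ref{lem:perm} as $\df(\Pi)\le c^*\delta^{1/6}$, with $c^*$ computable from $n$. The algorithm outputs a rational $\gamma\in(0,1/27]$ with $c^*(27\gamma)^{1/6}<\beta$. If $C(\psi)>\ell-\gamma$, then Lemmas~\ref{lem:code} and~\ref{lem:perm} give a permutation of defect less than $\beta$, and the machine halts by Lemma~\ref{lem:test}. In all cases $C(\psi)\le\ell$, since the share of user $8$ has $\ell$ qubits and the entanglement across a cut bounds the capacity.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: Achievability}\label{sec:achieve}

We show that
\begin{align}
C(\psi)\ge\ell-\df(\Pi) \label{eq:achieve}
\end{align}
for every $rN\times rN$ permutation matrix $\Pi$. If the machine halts, Lemma~\ref{lem:test} then gives $C(\psi)\ge\ell$, and Theorem~\ref{thm:main} follows.

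\emph{The measured variable.} Let $\Phi=I_m\otimes\Pi$. On a block of $N$ copies, define
\begin{align*}
M=(v+\Phi u,\ b,\ v'+\Phi u',\ b')\in\F^{2\ell N}.
\end{align*}
Since $\Phi$ is invertible, $x\mapsto(M,s)$ is a bijection. For uniform $X$, the variable $M$ is uniform, and $(u,u',e,e')$ is uniform given $M$.

Given $M$, the views $y_1,\dots,y_4$ are equivalent to $u$, $u'$, $u+u'$ and $u+Ju'$, the last because $\Phi J=J\Phi$. So $H(Y_j\,|\,M)=c_jN$ for $j\le4$. In $y_5$, the part $(\Delta,\Theta)$ contributes $\tau(\Phi)$ bits and the pattern contributes $2nN$. Each bit of $u'$ appears twice in $(u',v')$, up to a known constant, so it is selected at least once with probability $3/4$. Thus $H(Y_5\,|\,M)=(c_5+\df(\Pi))N$. Since $H(Y_j)=(c_j+\ell)N$,
\begin{align*}
H(M\,|\,Y_j)\le(\ell+\df(\Pi))N\qquad(j=1,\dots,5).
\end{align*}

\emph{The key.} Fix $\eta$ with $\df(\Pi)<\eta<\ell$, and take $T$ blocks. By the Slepian--Wolf theorem with a random linear hash, there is a linear function $F_0$ of $M^T$, with $\lceil(\ell+\eta)NT\rceil$ bits, such that each of the five pairs $(F_0,Y_j^T)$ determines $M^T$ with error tending to $0$ as $T\to\infty$. Let the key $W$ consist of $L=\lfloor(\ell-\eta)NT\rfloor$ linear forms in $M^T$ that are linearly independent modulo those of $F_0$. Then $W$ is uniform and independent of $F_0$.

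\emph{The scheme.} The users act in four steps.
\begin{itemize}
\item \emph{Decoding.} User $6$ computes $M^T$ into an ancilla, measures the ancilla and broadcasts $F_0$. Each user $j\le5$ computes its estimate of $M^T$ into an ancilla and measures it. No other register is measured.
\item \emph{Erasing the views.} Users $1,\dots,5$ measure all qubits of their views in the Hadamard basis and broadcast the outcomes $d_1,\dots,d_5$.
\item \emph{Reading the sign.} User $6$ applies $\ket x\mapsto(-1)^{\sum_jd_j\cdot y_j(x)}\ket{M^T}\ket s$ and measures $\ket s$ in the Hadamard basis. Users $7,\dots,K$ measure $t$.
\item \emph{Delivery.} User $6$ broadcasts $W$ plus the first $L$ bits of its outcome.
\end{itemize}
Compare this with the ideal process in which every ancilla receives the true $M^T$. With the measurements deferred, the two states after decoding have inner product equal to the probability that all five estimates are right, which tends to $1$. It is therefore enough to check that the ideal process has zero error.

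In the ideal process, the state given $M^T$ is the superposition in \eqref{eq:state} restricted to one string $x$ for each $s$. User $6$ holds $x$, so the marginal of the five views is diagonal. Hence $d_1,\dots,d_5$ are uniform and independent of $M^T$. Measuring them multiplies each term by $(-1)^{\sum_jd_j\cdot y_j(x)}$, and user $6$ removes this sign. What is left is proportional to
\begin{align*}
\sum_t\Big(\sum_s(-1)^{t\cdot s}\ket s_6\Big)\ket t_7\cdots\ket t_K .
\end{align*}
Users $6,\dots,K$ therefore obtain the same uniform string $t$ of $\ell NT\ge L$ bits, independent of $M^T$ and of all earlier messages. It serves as a one-time pad in the last step. All users learn $W$, and $W$ is independent of the public communication. Letting $\eta\downarrow\df(\Pi)$ proves \eqref{eq:achieve}.

\section{Conclusion}\label{sec:discussion}

For pure states of eight or more users, the conference key capacity and the GHZ distillation capacity cannot be approximated by any algorithm. The formulas for two users, for classical sources and for GHZ networks thus have no computable extension to all pure states. The obstruction is the choice of what to measure across many copies: the best choice can be a permutation of the copies' registers that solves an undecidable problem.

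The local dimensions of our states grow with the Turing machine, and the proof uses eight users. We do not settle pure states of three to seven users, or bipartite mixed states.

\appendix

\section{Proof of Lemma~\ref{lem:test}}\label{app:test}

A \emph{subgroup test} consists of a finite set of generators, a finite set $\cW$ of words in the generators and their inverses, and a family $\cA$ of subsets of $\cW$. An \emph{action} assigns a permutation of $[N]$ to each generator, for some $N$. A point $i\in[N]$ is \emph{bad} if $\{w\in\cW:w(i)=i\}\notin\cA$.

\begin{fact}[\cite{BCLV24,BCV25}]\label{fact:AL}
There is an algorithm that maps each Turing machine to a subgroup test and a rational $\lambda>0$, with the following property. If the machine halts, there are actions with an arbitrarily small fraction of bad points. If it does not halt, the fraction of bad points is at least $\lambda$ in every action.
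\end{fact}

This is the reduction from tailored games to subgroup tests in \cite{BCLV24}, whose soundness loss is explicit, applied to the games of \cite{BCV25}. In those papers a test is a probability distribution on finitely many conditions of the above form. Taking the conjunction of the conditions of positive probability preserves both cases.

\emph{Polynomial equations.} A \emph{partial permutation matrix} is a matrix over $\F$ with at most one $1$ in each row and each column. Products of such matrices are again of this form. A \emph{label} is a map $\alpha:\cW\to\{0,1,2,3\}$ with $\alpha^{-1}(0)\in\cA$. Take variables $P_g,P_{g^{-1}}$ for each generator $g$, and $D_\alpha,D'_\alpha$ for each label $\alpha$. Write $P_w$ for the product of the variables along a word $w$. Consider the polynomials
\begin{gather}
P_{g^{-1}}P_g+I,\qquad D_\alpha+D_\alpha'+I,\qquad \sum_\alpha D_\alpha+I, \label{eq:poly1}\\
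(P_w+I)D_\alpha\quad(\alpha(w)=0),\qquad D_\alpha P_wD_\alpha\quad(\alpha(w)\ne0). \label{eq:poly2}
\end{gather}
For an assignment of $N\times N$ partial permutation matrices to the variables, let $\mathbf P$ be the matrix with $N$ columns obtained by stacking the values of all these polynomials.

\emph{From an action to matrices.} Given an action, let $P_g,P_{g^{-1}}$ be its permutation matrices. For each $w$, give color $0$ to its fixed points. Color its other cycles with $1,2,3$ so that $i$ and $w(i)$ have different colors. The colors of a point that is not bad form a label. Let $D_\alpha$ be the diagonal projection onto the points with label $\alpha$, and let $D'_\alpha=I+D_\alpha$. All polynomials vanish except the third in \eqref{eq:poly1}, which is the projection onto the bad points. So $\rk\mathbf P$ is the number of bad points.

\emph{From matrices to an action.} Conversely, take any assignment, and let $\Omega$ be the set of nonzero columns of $\mathbf P$. Every row and column of $\mathbf P$ has at most $c$ ones, where $c$ is the total number of monomials in \eqref{eq:poly1} and \eqref{eq:poly2}. A basis chosen among the columns meets at most $c\rk\mathbf P$ rows, and every nonzero column meets one of these rows. Hence $|\Omega|\le c^2\rk\mathbf P$.

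Write $\mathbf 1_i$ for the $i$th unit vector. For $i\notin\Omega$ we have $P_{g^{-1}}P_g\mathbf 1_i=\mathbf 1_i$. So there is a permutation, which we assign to $g$, that agrees with $P_g$ outside $\Omega$, and its inverse agrees with $P_{g^{-1}}$ on all but $|\Omega|$ points. All but $(1+\sum_{w\in\cW}|w|)|\Omega|$ points $i$ then lie outside $\Omega$ and satisfy $P_w\mathbf 1_i=\mathbf 1_{w(i)}$ for every $w\in\cW$.

Fix such a point $i$. The vectors $D_\alpha\mathbf 1_i$ and $D'_\alpha\mathbf 1_i$ have weight at most $1$ and sum to $\mathbf 1_i$, so each is $0$ or $\mathbf 1_i$. By the third polynomial in \eqref{eq:poly1}, some label $\alpha$ has $D_\alpha\mathbf 1_i=\mathbf 1_i$. By \eqref{eq:poly2}, $w(i)=i$ exactly when $\alpha(w)=0$, so $i$ is not bad.

By Fact~\ref{fact:AL}, the infimum of $\rk\mathbf P/N$ over all assignments is therefore $0$ if the machine halts, and otherwise it is at least
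\begin{align*}
\beta=\frac{\lambda}{c^2\big(1+\sum_{w\in\cW}|w|\big)}.
\end{align*}

\emph{One permutation.} Number the variables $P_1,\dots,P_{r/4}$; this defines $r$. View an $rN\times rN$ permutation matrix $\Pi$ as an $r\times r$ array of $N\times N$ blocks, and assign to $P_j$ the diagonal block $\Pi_{j,j}$, a partial permutation matrix. Every assignment arises in this way. Indeed, for a partial permutation matrix $P$,
\begin{align*}
\begin{pmatrix}P&I+PP^{\mathsf T}\\ I+P^{\mathsf T}P&P^{\mathsf T}\end{pmatrix}
\end{align*}
is a permutation matrix. We place it, with $P=P_j$, on the block indices $j$ and $j+r/4$, and place the identity on the remaining indices.

\emph{The linear maps.} Choose a sequence of steps $z_l=P_{j(l)}z_{i(l)}$, for $l=2,\dots,m$ with $i(l)<l$, such that every monomial in \eqref{eq:poly1} and \eqref{eq:poly2}, applied to a vector $z_1$, is one of $z_1,\dots,z_m$. On a letter $(u,v)$, let $z_1$ be the first bit of $u^1$, and for $l\ge2$ let $z_l$ be bit $j(l)$ of $v^l$. Define
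\begin{align*}
\Delta^l(u,v)=u^l+z_{i(l)}\mathbf 1_{j(l)}\qquad(l=2,\dots,m).
\end{align*}
Let $\Theta(u,v)$ have one bit for each polynomial, the sum of the $z_l$ that correspond to its monomials. Property (a) holds by construction.

Now take strings of $N$ letters with $v^l=\Pi u^l$ for all $l$. By (a), $u\mapsto\Delta(u,v)$ has rank $(n-r)N$, and its kernel is parametrized by $u^1$. On this kernel, $u^l$ is $z_{i(l)}$ in position $j(l)$ and zero elsewhere. Hence $z_l=\Pi_{j(l),j(l)}z_{i(l)}$ and $\Theta(u,v)=\mathbf Pz_1$, with $z_1\in\F^N$ arbitrary. It follows that
\begin{align*}
\tau(I_m\otimes\Pi)=(n-r)N+\rk\mathbf P,
\end{align*}
that is, $\df(\Pi)=\rk\mathbf P/N$. This proves (b). \qed

\end{document}
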